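\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\erfinv}{erfinv}

\begin{document}

\title{Exact $\ell_1$-optimization weak thresholds at logarithmic coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\vspace*{0.1in}

Stojnic \cite{St09,St13} proved matching lower and upper bounds on the weak threshold of $\ell_1$-optimization for under-determined linear systems with Gaussian matrices. We show that, for vectors with random support and signs, the same threshold holds for every deterministic matrix whose row-space projection has an asymptotically constant diagonal and off-diagonal entries of size $\mu=o(1/\log n)$. The best earlier criterion, due to Chen et al.\ \cite{ChenB}, requires the columns of the centered projection to have $\ell_4$ norm $O(n^{-1/4})$. Our condition cannot be relaxed to $O(1/\log n)$, and our bound $2e^{-c/\mu}$ on the failure probability is optimal up to the value of $c$. The result covers real, complex and block-sparse vectors. The upper bound on the threshold needs only $\mu=o(1)$. It does not extend to all matrices: we construct coherent ones for which $O(k\sqrt{\log(n/k)})$ equations suffice.

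\vspace*{0.2in}\noindent{\bf Index Terms: Sparse recovery; weak threshold; universality; coherence.}

\section{Introduction}\label{sec:intro}

The problem studied here is the recovery of a $k$-sparse vector $x$ of length $n$ from $m<n$ equations
\begin{equation}\label{eq:system}
Ax=y.
\end{equation}
We work in the linear regime, where $m/n$ and $k/n$ are close to constants $\alpha,\beta\in(0,1)$. The algorithm is $\ell_1$-optimization, also called basis pursuit:
\begin{equation}\label{eq:l1}
\min\ \|x\|_1\qquad\text{subject to}\qquad Ax=y.
\end{equation}
The \emph{weak threshold} $\beta_w$ is the largest $\beta$ for which (\ref{eq:l1}) recovers a typical $x$. Here ``typical'' means that the support is uniformly random, the signs are independent and uniform, and the magnitudes are arbitrary. For a Gaussian $A$ this is equivalent, by symmetry, to fixing the support and the signs in advance.

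For Gaussian $A$, Donoho \cite{Do06} computed the threshold from the neighborliness of projected cross-polytopes. Stojnic derived it from Gordon's inequalities, proving the lower bound in \cite{St09} and the upper bound in \cite{St13}; see also \cite{CRPW,ALMT}. Recovery succeeds if $\alpha>\alpha_w(\beta)$ and fails if $\alpha<\alpha_w(\beta)$, with $\alpha_w$ given by (\ref{eq:aw}) below. The same curve was obtained for other matrices with independent entries in \cite{BLM,OT}.

Experiments \cite{DT09,MJGD} found this curve also for partial Fourier and Hadamard matrices and for many deterministic frames. To discuss such matrices, let $P$ be the orthogonal projection onto the row space of $A$ and put
\begin{equation}\label{eq:munu}
\mu=\max_{i\ne j}|P_{ij}|,\qquad \nu=\max_j|P_{jj}-\alpha|.
\end{equation}
If the columns of $A$ form a unit-norm tight frame, then $\nu=|m/n-\alpha|$ and $\mu$ is $m/n$ times the usual coherence. Three lines of earlier work are relevant.

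The first is based on coherence. Cand\`es and Plan \cite{CP}, building on work of Tropp (see \cite{Tr}), need only coherence $O(1/\log n)$, but they reach only sparsity of order $n/\log n$. The second proves universality of first-order methods and of strongly convex regression \cite{DLS,DSL,WZF,GJKP}. For deterministic matrices these results assume entries of size $n^{-1/2+o(1)}$. They describe averages over the coordinates, which does not settle exact recovery.

The third is closest to this paper. Chen, Zhang, Ji, Dong and Liu proved recovery at linear sparsity for subsampled unitary matrices \cite{ChenA}. They then obtained the Gaussian threshold, over $\R$ and $\mathbb{C}$, under the criterion
\begin{equation}\label{eq:l4}
\max_j\|(P-\tfrac mn I)e_j\|_4=O(n^{-1/4})
\end{equation}
\cite[Theorem 1]{ChenB}. This covers subsampled Fourier and Hadamard matrices and equiangular tight frames. However, $n^{-1/4}$ is the smallest order that the left side of (\ref{eq:l4}) can have, so every column must be spread over a positive fraction of all the coordinates.

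In this paper we determine how much incoherence is actually needed.
\begin{enumerate}
\item If $\alpha>\alpha_w(\beta)$, $\nu\le c$ and $\mu\le c/\log n$, then (\ref{eq:l1}) succeeds with probability at least $1-2e^{-c/\mu}$. If $\alpha<\alpha_w(\beta)$ and $\mu,\nu\le c$, it fails with probability at least $1-2e^{-cn}$ (Theorem \ref{thm:main}). Since (\ref{eq:l4}) implies $\mu=O(n^{-1/4})$ and $\nu\to0$, this contains the theorem of \cite{ChenB}.
\item The scale $1/\log n$ and the exponent $1/\mu$ are both optimal (Theorem \ref{thm:sharp}).
\item For arbitrary matrices the Gaussian threshold is not even an upper bound (Theorem \ref{thm:beat}).
\end{enumerate}

Our outline is shared with \cite{ChenA,ChenB}: build an approximate dual certificate by a finite iteration, express it as a Lipschitz function of a Gaussian vector, control its error over the null space, and gain a margin by thinning the support. Two ingredients take us to the logarithmic scale. One is a comparison theorem that holds at \emph{every} coordinate and needs no rate in $\mu\to0$. The other is a procedure that removes the large entries of the error without increasing its Lipschitz constant.

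Section \ref{sec:key} collects the tools and proves the comparison theorem. Sections \ref{sec:upper} and \ref{sec:lower} bound $\beta_w$ from above and from below for incoherent $A$. Section \ref{sec:coherent} treats coherent $A$, and Section \ref{sec:discuss} discusses the results.

\section{Key theorems}\label{sec:key}

We treat real, complex and block-sparse vectors together. Fix $d\ge1$. A vector $x$ has $n$ blocks $x_j\in\R^d$, and sparsity counts blocks. We write $|\cdot|$ for the Euclidean norm of a block or a tensor, and $\|x\|_1,\|x\|_2,\|x\|_\infty$ for the norms of $(|x_1|,\dots,|x_n|)$. The operator norm is $\|\cdot\|$, and $\|X\|_{L^p}=(\E|X|^p)^{1/p}$. The letter $g$ always denotes a standard Gaussian vector.

The real matrix $A$ has $dn$ columns and row space $V$. The projection $P$ onto $V$ has $d\times d$ blocks $P_{ij}$, and $Q=I-P$. Definition (\ref{eq:munu}) becomes
\[
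\mu=\max_{i\ne j}\|P_{ij}\|,\qquad \nu=\max_j\|P_{jj}-\alpha I_d\|.
\]
The real case is $d=1$. A complex matrix, regarded as a real-linear map, is an instance of $d=2$ with the same $\mu$ and $\nu$. With $Z$ standard Gaussian in $\R^d$, let
\begin{equation}\label{eq:aw}
\alpha_w(\beta)=\min_{\tau\ge0}\ \frac1d\Big(\beta(d+\tau^2)+(1-\beta)\E(|Z|-\tau)_+^2\Big).
\end{equation}
This function is concave, hence continuous on $(0,1)$. The minimizer is positive and satisfies
\begin{equation}\label{eq:tau}
\beta\tau=(1-\beta)\E(|Z|-\tau)_+.
\end{equation}

The \emph{pattern} of $x$ is the vector $\xi$ with $\xi_j=x_j/|x_j|$ on the support $S$ and $\xi_j=0$ elsewhere. A \emph{$\beta$-pattern} has independent blocks, each uniform on the unit sphere with probability $\beta$ and zero otherwise. Put
\[
K_\xi=\{v:\ v_S=\xi_S,\ \|v\|_\infty\le1\},\qquad
F_\xi(w)=\min_{v\in K_\xi}\ip vw=\sum_{j\in S}\ip{\xi_j}{w_j}-\sum_{j\notin S}|w_j|.
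\]
The first theorem is the usual null-space characterization (compare \cite[Theorem 1]{St13}).

\begin{theorem}\label{thm:null}
For every $w$ we have $\|x-w\|_1\ge\|x\|_1-F_\xi(w)$. The vector $x$ solves (\ref{eq:l1}) with $y=Ax$ if and only if $V$ meets $K_\xi$. In particular, it is not a solution if $F_\xi(w)>0$ for some $w\in V^\perp$.
\end{theorem}
\begin{proof}
The set $K_\xi$ is the subdifferential of $\|\cdot\|_1$ at $x$. The claims are the subgradient inequality and the optimality condition on $x+V^\perp$.
\end{proof}

\begin{theorem}[Gordon \cite{Go}]\label{thm:gordon}
Let $T$ be a closed subset of the unit sphere, and let $\omega(T)=\E\sup_{w\in T}\ip gw$. If $\Delta=M/\sqrt{M+1}-\omega(T)$ is positive, then a uniformly distributed subspace of codimension $M$ meets $T$ with probability at most $3.5e^{-\Delta^2/18}$.
\end{theorem}

We also use five standard facts.
\begin{enumerate}
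\item[(F1)] (Maurey and Pisier \cite{Pi}.) Let $g'$ be an independent copy of $g$. Then $g_\theta=g\sin\theta+g'\cos\theta$ and $h_\theta=g\cos\theta-g'\sin\theta$ are independent standard Gaussian vectors. A $C^1$ map $\Phi$ with bounded Jacobian $J$ satisfies
\begin{equation}\label{eq:pisier}
\Phi(g)-\E\Phi=\E_{g'}\int_0^{\pi/2}J(g_\theta)h_\theta\,d\theta .
\end{equation}
A real $L$-Lipschitz $\Phi$ satisfies $\|\Phi-\E\Phi\|_{L^p}\le C\sqrt p\,\|\nabla\Phi\|_{L^p}$ for $p\ge2$. Also $\operatorname{Var}\Phi\le L^2$ and $\Prob(\Phi-\E\Phi\ge u)\le e^{-u^2/2L^2}$ \cite{BoLuMa}.
\item[(F2)] (Hypercontractivity \cite{Ja}.) A polynomial $X$ of degree $D$ in $g$ satisfies $\|X\|_{L^p}\le(p-1)^{D/2}\|X\|_{L^2}$ for $p\ge2$.
\item[(F3)] (\cite[Theorem 6.7]{BoLuMa}.) Let $\Gamma$ be a function of independent variables, and let $\Gamma_j$ be its infimum over the $j$th one. If $\sum_j(\Gamma-\Gamma_j)^2\le\sigma^2$, then $\Prob(\Gamma>\E\Gamma+u)\le e^{-u^2/2\sigma^2}$.
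\item[(F4)] (Nash-Williams \cite{NW}, Tutte \cite{Tu}.) A multigraph has two edge-disjoint spanning trees if every partition of its vertices into $l$ parts has at least $2(l-1)$ crossing edges. In a $4$-edge-connected multigraph there are at least $2l$ when $l\ge2$, so two such trees exist even after any two edges are deleted.
\item[(F5)] (Concentration on the sphere.) Let $P$ project onto a uniformly distributed $M$-dimensional subspace of $\R^N$, and fix $u,u'$ of norm at most one. Then $|\ip u{Pu'}-\frac MN\ip u{u'}|\le C\sqrt{\log N/N}$ with probability at least $1-N^{-3}$.
\end{enumerate}

We now state the comparison theorem. A tensor-valued map of one or several blocks is called \emph{equivariant} if it commutes with the action of the orthogonal group $O(d)$. For $d=1$ this only prescribes its parity.

\begin{theorem}[Comparison at every coordinate]\label{thm:comp}
Let $f:\R^d\times\R^d\to\R^d$ be equivariant, bounded and $C^1$, with bounded derivatives. Define
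\begin{equation}\label{eq:iter}
z^0=0,\qquad v_j^t=f(z_j^t,g_j),\qquad z^{t+1}=Pv^t,\qquad r^t=Qv^t .
\end{equation}
For each $t$ there is a number $\rho_t=\rho_t(f,\alpha)$ with the following property. For every $\epsilon>0$ there is $c>0$ such that $\mu+\nu\le c$ implies
\[
\max_j\big|\,\|r_j^t\|_{L^2}-\rho_t\big|\le\epsilon .
\]
\end{theorem}

Call a sequence of projections \emph{flat} if $\mu+\nu\to0$. Since $P_{jj}-P_{jj}^2=\sum_{i\ne j}P_{ji}P_{ij}$, we have $n\to\infty$ along a flat sequence. All blocks of $\Psi=P-\alpha I$ then tend to zero uniformly, and
\begin{equation}\label{eq:psi}
\Psi^2=\alpha(1-\alpha)I+(1-2\alpha)\Psi .
\end{equation}

As in \cite{BLM,DLS,WZF,GJKP}, we use sums indexed by graphs. A \emph{network} is a finite connected multigraph, possibly with loops, with a root $o$. Each edge $e=(u,u')$ carries a $dn\times dn$ matrix $W_e$. Each vertex $u$ carries tensors $T_u(j)$, $1\le j\le n$, with one $\R^d$-index for each edge-end at $u$. Given a labeling $\pi$ of the vertices by $\{1,\dots,n\}$, contract the tensors $T_u(\pi(u))$ with the blocks $(W_e)_{\pi(e)}=(W_e)_{\pi(u)\pi(u')}$. The \emph{value at $i$} is the sum of these contractions over all labelings with $\pi(o)=i$.

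\begin{lemma}\label{lem:graph}
Fix a network in which all degrees are even. Suppose that, along a flat sequence,
\[
\|W_e-a_eI-b_e\Psi\|\to0,\qquad \max_j|T_u(j)-T_u|\to0,
\]
where $a_e,b_e$ are constants and the tensors $T_u$ are $O(d)$-invariant. Then the value at $i$ converges to a constant, uniformly in $i$.
\end{lemma}
\begin{proof}
We use induction on the number of vertices. The diagonal blocks of $W_e$ tend uniformly to $a_eI_d$, so loops can be absorbed into the vertex tensors. This settles the case of one vertex.

In general, remove the loops, write each $W_e$ as $a_eI+(W_e-a_eI)$, and expand. An edge carrying $I$ can be contracted, which preserves the hypotheses and removes a vertex. So we may assume that all $a_e$ vanish. Then all blocks of all $W_e$ are uniformly $o(1)$.

Suppose that the graph induced on a vertex set $X$ contains two edge-disjoint spanning trees and one more edge. We claim that for $u,u'\in X$ and all vectors $y,y'$,
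\begin{equation}\label{eq:trees}
\sum_{\pi:X\to\{1,\dots,n\}}|y_{\pi(u)}|\,|y'_{\pi(u')}|\prod_{e\subset X}\|(W_e)_{\pi(e)}\|\le o(1)\,\|y\|_2\|y'\|_2 .
\end{equation}
Indeed, the edges outside the trees contribute a factor $o(1)$. Apply Cauchy--Schwarz, putting $y$ with the first tree and $y'$ with the second. In each of the two resulting sums, sum out the labels from the leaves toward $u$ or $u'$. Each step costs a bounded factor, because $\sum_j\|W_{ij}\|^2\le d\|W\|^2$ and likewise for columns. This proves (\ref{eq:trees}).

If the graph is $4$-edge-connected, (F4) lets us apply (\ref{eq:trees}) to the whole graph, with $u=u'=o$ and $y=y'$ a unit vector supported on block $i$. The value tends to zero.

Otherwise, since all cuts are even, some vertex set avoiding $o$ has exactly two boundary edges. Take a minimal such set $X$. Let its boundary edges $e,e'$ end at $u,u'\in X$. Summing over the labels in $X$ replaces $X$, $e$ and $e'$ by a single edge carrying $W_eM_XW_{e'}$, up to transposes. Here $M_X$ is the matrix obtained by contracting everything inside $X$.

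If $|X|=1$, then $M_X$ is block diagonal and its blocks tend uniformly to an invariant $d\times d$ matrix, that is, to a multiple of $I_d$.

If $|X|\ge2$, add an edge $uu'$ to the graph induced on $X$. We check that the result is $4$-edge-connected. In any bipartition of $X$, one side $Y$ contains at most one of the two boundary edge-ends. By minimality, $Y$ has at least four boundary edges in the original graph. If $e$ or $e'$ is among them, the edge $uu'$ takes its place. Now delete $uu'$ and one more edge, and apply (F4). Then (\ref{eq:trees}) gives $\|M_X\|\to0$.

In both cases the new edge has the required form, by (\ref{eq:psi}). The new network has even degrees and fewer vertices, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
It suffices to prove that, along every flat sequence, $\|r_j^t\|_{L^2}$ converges to a constant uniformly in $j$. Two flat sequences can be interleaved, so the constant is the same for all of them, and the statement follows by contradiction. Fix a flat sequence.

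\emph{Diagrams.} A \emph{diagram} is a network whose edges all carry $P$ and whose vertex tensors are $q_u(g_j)$, where the $q_u$ are equivariant polynomials independent of $n$. We allow extra free indices at the root, so the value may be a tensor. A \emph{diagram polynomial} is a finite sum of diagrams. This class is closed under multiplication by $P$ (attach a new root) and under blockwise equivariant polynomial maps (glue roots).

Suppose the vertex polynomials depend on a pair $(g_j,g_j')$, and we average over $g'$. For a fixed labeling, the moment--cumulant formula gives a sum over partitions of the vertex set of products of joint cumulants. By independence, the cumulant of a class vanishes unless all its vertices have the same label $j$. In that case it is an equivariant polynomial in $g_j$. So the average is again a diagram polynomial, obtained by merging each class into one vertex.

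In the same way, the expectation of a scalar diagram polynomial is a sum of networks with constant invariant tensors. Since $-I_d\in O(d)$, those with a vertex of odd degree vanish. Lemma \ref{lem:graph} now gives:
\begin{equation}\label{eq:conv}
\text{for a scalar diagram polynomial $Y$, $\E Y_i$ converges to a constant uniformly in $i$.}
\end{equation}

Call a random field $X=(X_i)$ \emph{approximable} if for all $p\ge2$ and $\delta>0$ there is a diagram polynomial $Y$ with $\limsup\max_i\|X_i-Y_i\|_{L^p}\le\delta$. We show by induction that every $z^t$ is approximable. This is clear for $t=0$; assume it for $z^0,\dots,z^t$.

\emph{Blockwise functions.} Each $z^s$ is an odd function of $g$ with a Lipschitz constant independent of $n$. By (F1), the pairs $(z_j^s,g_j)$ satisfy a common subgaussian tail bound. A bounded continuous function $\phi$ can be approximated by one polynomial $q$ in $L^p$ of all laws satisfying this bound. To see this, approximate $\phi$ on a large cube by a trigonometric polynomial bounded by $\sup|\phi|+1$, and truncate the Taylor series of the latter.

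If $\phi$ is equivariant, averaging over $O(d)$ makes $q$ equivariant. With $q$ fixed and $s\le t$, substitute into $q$ a sufficiently accurate diagram approximation of $z^s$. By H\"older's inequality, $\phi(z^s,g)$ is approximable. This applies to $v^s$ and to the fields $D_s=\partial_zf(z^s,g)$ and $E_s=\partial_gf(z^s,g)$, which we regard as block diagonal matrices.

\emph{The Jacobian.} The Jacobian of $z_i^{t+1}$ is the $d\times dn$ matrix
\[
J_i=\sum_{s=0}^t\big(PD_t\,PD_{t-1}\cdots PD_{s+1}\,PE_s\big)_{i,\cdot}\,.
\]
In each term we replace the block diagonal factors by diagram polynomials, one at a time, from left to right. Let $D$ be the next factor. Let $B$ be the $i$th block row of the product to its left, in which the replacements have already been made.

The sum $\sum_j|B_j|^2=\operatorname{tr}BB^T$ is the value at $i$ of a scalar diagram polynomial. By (\ref{eq:conv}), its expectation is bounded. The entries of $B$ are polynomials in $g$ of bounded degree, so (F2) gives $\sum_j\|B_j\|_{L^{2p}}^2\le C'$. Here $C'$ depends on $p$ and on the earlier choices, but not on $n$ or $i$. Therefore
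\[
\|B(D-\tilde D)\|_{L^p}^2\le\sum_j\|B_j\|_{L^{2p}}^2\|D_j-\tilde D_j\|_{L^{2p}}^2\le C'\max_j\|D_j-\tilde D_j\|_{L^{2p}}^2,
\]
where $D_j$ now denotes the $j$th block of $D$. We can choose the diagram polynomial $\tilde D$ to make this arbitrarily small. The factors to the right of $D$ are still the original ones, and they have bounded operator norm.

After all the replacements we have $\tilde J_i$ with $\limsup\max_i\|J_i-\tilde J_i\|_{L^p}\le\delta$. Put
\[
Y_i=\E_{g'}\int_0^{\pi/2}\tilde J_i(g_\theta)h_\theta\,d\theta .
\]
The integrand is a finite sum of diagrams in $(g,g')$ with coefficients polynomial in $\sin\theta$ and $\cos\theta$. Hence $Y$ is a diagram polynomial. Oddness gives $\E z_i^{t+1}=0$. By (\ref{eq:pisier}) and the independence of $g_\theta$ and $h_\theta$,
\[
\|z_i^{t+1}-Y_i\|_{L^p}\le C\sqrt p\,\|J_i-\tilde J_i\|_{L^p}.
\]
So $z^{t+1}$ is approximable, and so is $r^t=v^t-z^{t+1}$. Applying (\ref{eq:conv}) to the squared norms of the approximants of $r^t$ finishes the proof.
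\end{proof}

\section{Upper-bounding $\beta_w$ -- incoherent $A$}\label{sec:upper}

Theorem \ref{thm:comp} lets us evaluate $\rho_t$ on the row space of a Gaussian matrix. We therefore begin with robust forms of the Gaussian bounds. The width computations are of the kind used in \cite{St09,St13,CRPW,ALMT}.

Let $K$ be compact and convex, let $\tau>0$ and $R\ge0$, and put
\[
T=\{w:\ \|w\|_2=1,\ \min_{v\in K}\ip vw\ge-R\}.
\]
For $w\in T$ and $v\in K$ we have $\ip gw\le\|g+\tau v\|_2+\tau R$. Hence, with $\dist$ the Euclidean distance,
\begin{equation}\label{eq:width}
\omega(T)\le\E\dist(g,\tau K)+\tau R .
\end{equation}
If $V^\perp$ misses $T$, then the support function of $QK$ exceeds $R$ on the unit sphere of $V^\perp$. In that case
\begin{equation}\label{eq:ball}
QK\supset\{w\in V^\perp:\ \|w\|_2\le R\},
\end{equation}
and in particular $V$ meets $K$.

\begin{lemma}\label{lem:haar}
Let $V$ be uniformly distributed of dimension $\lfloor\alpha dn\rfloor$, and let $\xi$ be an independent $\beta$-pattern. There is $b>0$ such that the following holds with probability tending to one.
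\begin{enumerate}
\item If $\alpha>\alpha_w(\beta)$, then (\ref{eq:ball}) holds with $K=K_\xi$ and $R=b\sqrt n$.
\item If $\alpha<\alpha_w(\beta)$, then $\dist(V,K_\xi)\ge b\sqrt n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on a pattern with $|S|=\beta n+o(n)$. Let $\tau$ be the minimizer in (\ref{eq:aw}), and write $\alpha_w=\alpha_w(\beta)$. Then $\E\dist(g,\tau K_\xi)^2=dn(\alpha_w+o(1))$. For small $b$, part 1 follows from (\ref{eq:width}) and Theorem \ref{thm:gordon}.

For part 2, let $p$ be the projection of $g$ onto $\tau K_\xi$, and let $y=g-p$. Then
\[
\Sigma:=\max_{v\in K_\xi}\ip yv=\frac{\ip yp}\tau=\sum_{j\in S}(\ip{g_j}{\xi_j}-\tau)+\sum_{j\notin S}(|g_j|-\tau)_+ .
\]
By (\ref{eq:tau}) and independence, $\E|\Sigma|=o(n)$. It follows that
\[
\E\|p\|_2^2=dn-\E\|y\|_2^2-2\tau\E\Sigma=dn(1-\alpha_w+o(1)).
\]
Let $u$ be within distance $b\sqrt n$ of $K_\xi$. For small $b$ we have $\|u\|_2\ge\frac12\sqrt{\beta n}$, and so
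\[
\frac{\ip gu}{\|u\|_2}\le\|p\|_2+\frac{2(|\Sigma|+b\sqrt n\,\|y\|_2)}{\sqrt{\beta n}} .
\]
The set of all such $u/\|u\|_2$ thus has width at most $\sqrt{dn}\,(\sqrt{1-\alpha_w}+O(b)+o(1))$. The codimension of $V$ is at least $(1-\alpha)dn$, and $1-\alpha>1-\alpha_w$. For small $b$, Theorem \ref{thm:gordon} shows that $V$ misses this set with probability tending to one.
\end{proof}

We now set up the iteration that both bounds will use. Fix $0<\beta_0<\beta_1<1$, and choose $R_0>R_1>0$ with $\Prob(|Z|\ge R_l)=\beta_l$. The vector $\xi^{(l)}$ with blocks $\mathbf 1_{\{|g_j|\ge R_l\}}\,g_j/|g_j|$ is a $\beta_l$-pattern.

Let $\chi$ equal $0$ on $[0,R_1]$, equal $1$ on $[R_0,\infty)$, and be linear in between. Let $I(g_j)$ be the closed ball with center $\chi(|g_j|)g_j/|g_j|$ and radius $1-\chi(|g_j|)$. The product $K(g)=\prod_jI(g_j)$ satisfies
\begin{equation}\label{eq:sandwich}
K_{\xi^{(1)}}\subset K(g)\subset K_{\xi^{(0)}} .
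\end{equation}

Let $\bar f(z_j,g_j)$ be the projection of $z_j$ onto $I(g_j)$. This map is equivariant and bounded by one. It is $1$-Lipschitz in $z_j$ and $\Lambda$-Lipschitz in $g_j$, for some $\Lambda=\Lambda(\beta_0,\beta_1,d)\ge1$. Given $\delta>0$, convolution with a narrow radial bump gives a smooth $f$ with the same properties and with $|f-\bar f|\le\delta$.

Let $v^t,r^t$ be the iterates (\ref{eq:iter}) for $f$, and let $\bar v^t,\bar r^t$ be those for $\bar f$. The latter are alternating projections between $V$ and $K(g)$. By induction,
\begin{equation}\label{eq:lip}
r^t\text{ is odd and $L_t$-Lipschitz in }g,\quad L_t=(t+1)\Lambda,\qquad \|r^t-\bar r^t\|_2\le(t+1)\delta\sqrt n .
\end{equation}
For a uniformly distributed $V$ of dimension $\lfloor\alpha dn\rfloor$, (F5) shows that $\mu+\nu\to0$ in probability. Since $\|r^t\|_2^2\le n$, Theorem \ref{thm:comp} gives
\begin{equation}\label{eq:rho}
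\rho_t^2=\lim_{n\to\infty}\frac1n\,\E_{V,g}\|r^t\|_2^2\qquad\text{for this random }V.
\end{equation}

Assume now that $\alpha<\alpha_w(\beta)$. Take $\beta_1=\beta$, and take $\beta_0<\beta$ with $\alpha<\alpha_w(\beta_0)$. Let $b$ be given by Lemma \ref{lem:haar} for $\beta_0$. Choose $t$ with $2/\sqrt{t+1}\le b/8$, and put $\delta=b/(8(t+1))$. The vector $v^t$ is within $\delta\sqrt n$ of $K_{\xi^{(0)}}$, so (\ref{eq:rho}) gives $\rho_t\ge b-\delta\ge7b/8$.

Return to a deterministic $A$ with $\mu+\nu$ small, so that $n$ is large. Theorem \ref{thm:comp} and the bound $\operatorname{Var}\|r^t\|_2\le L_t^2$ give
\begin{equation}\label{eq:big}
\E\|r^t\|_2\ge b\sqrt n/2 .
\end{equation}
Suppose that $V$ contains a point $v^*$ of $K_{\xi^{(1)}}$. Then $v^*\in K(g)$, and for every $s$,
\[
\|\bar v^{s+1}-v^*\|_2^2\le\|P\bar v^s-v^*\|_2^2=\|\bar v^s-v^*\|_2^2-\|\bar r^s\|_2^2 .
\]
Also $\|\bar r^{s+1}\|_2\le\|\bar v^{s+1}-P\bar v^s\|_2\le\|\bar r^s\|_2$. Summing over $s\le t$ gives $(t+1)\|\bar r^t\|_2^2\le4n$. By (\ref{eq:lip}), $\|r^t\|_2\le b\sqrt n/4$. Comparing with (\ref{eq:big}) and using (F1), we obtain for a $\beta$-pattern $\xi$
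\begin{equation}\label{eq:upper}
\Prob(V\text{ meets }K_\xi)\le\exp\big(-b^2n/(32L_t^2)\big).
\end{equation}
This is the upper bound on $\beta_w$.

\section{Lower-bounding $\beta_w$ -- incoherent $A$}\label{sec:lower}

In this section $\alpha>\alpha_w(\beta)$, and constants $C$ depend only on $\alpha$ and $d$. The quantity to be controlled is
\[
\Gamma(\xi)=\max_{w\in W}F_\xi(w),\qquad W=\{w\in V^\perp:\ \|w\|_1=1\}.
\]
By Theorem \ref{thm:null}, recovery succeeds if $\Gamma(\xi)<0$. Choose $s>0$ and $\beta_1>\beta_0=\beta+2s$ with $\alpha>\alpha_w(\beta_1)$, and run the iteration of Section \ref{sec:upper}.

We first show that $\rho_t$ decays geometrically. This is the classical linear convergence of alternating projections under a regularity condition \cite{BB}. Let $V$ be uniformly distributed. By Lemma \ref{lem:haar} and (\ref{eq:sandwich}), with probability tending to one (\ref{eq:ball}) holds for $K(g)$ with $R=b\sqrt n$.

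On this event write $v=\bar v^t$ and $r=\bar r^t$, and suppose $r\ne0$. Pick $v'\in K(g)$ with $Qv'=-b\sqrt n\,r/\|r\|_2$, and put
\[
u=v+\frac{\gamma\|r\|_2}{\|r\|_2+b\sqrt n}(v'-v)\in K(g),\qquad \gamma=\frac{b^2}{4+b^2}.
\]
Then $Qu=(1-\gamma)r$ and $\|u-v\|_2\le2\gamma\|r\|_2/b$. Since $\bar v^{t+1}$ is the point of $K(g)$ nearest to $Pv$,
\[
\|\bar r^{t+1}\|_2^2\le\|u-Pv\|_2^2\le\|Qu\|_2^2+\|u-v\|_2^2\le\lambda^2\|r\|_2^2,\qquad\lambda=\frac2{\sqrt{4+b^2}}<1 .
\]
Thus $\|\bar r^t\|_2\le\lambda^t\sqrt n$. With $\delta=\lambda^t/(t+1)$, (\ref{eq:lip}) and (\ref{eq:rho}) give $\rho_t\le2\lambda^t$.

Return to a deterministic $A$. If $\mu+\nu$ is small in terms of $t$, Theorem \ref{thm:comp} gives $\|r_j^t\|_{L^2}\le3\lambda^t$ for all $j$. By oddness and (F1), $\|r_j^t\|_{L^8}\le CL_t$. Interpolating,
\begin{equation}\label{eq:small}
\max_j\|r_j^t\|_{L^4}\le CL_t\lambda^{t/3}.
\end{equation}
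So the error is exponentially small in its own Lipschitz constant. It may still be large at a small fraction of the coordinates, and the next lemma removes these. Repeated soft thresholding was used for a similar purpose in \cite[Lemma 1]{ChenA}, with fresh random rows in each round. Here every round uses the same projection $Q$, so the Lipschitz constant does not grow. We write $\dist_\infty$ for the distance in $\|\cdot\|_\infty$.

\begin{lemma}\label{lem:spikes}
There is $c_1=c_1(\alpha,d)\in(0,1)$ with the following property. Let $n\ge8$, $\nu\le\alpha/2$ and $0<\mu\log n\le1$. Let $r$ be an odd $L$-Lipschitz function of $g$, where $L\ge1$. If $\max_j\|r_j\|_{L^4}\le a\le c_1/L^2$, then
\[
\E\dist_\infty(r,V)\le Ca^{1/4}+CL(\mu\log n)^{1/3}.
\]
\end{lemma}
\begin{proof}
Let $\phi_\tau(r)$ have blocks $(1-\tau/|r_j|)_+r_j$. The map $\phi_\tau$ is odd and $1$-Lipschitz, and $\|r-\phi_\tau(r)\|_\infty\le\tau$. We claim that if $\|u\|_2\le1$, $\|u\|_\infty\le\mu$ and $p\ge2$, then
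\begin{equation}\label{eq:noise}
\|\ip u{\phi_\tau(r)}\|_{L^p}\le CL\sqrt p\,\frac{a^2}{\tau^2}+C\,\frac{p\mu L^2}\tau .
\end{equation}
The variable on the left is odd, hence centered. The terms with $|r_j|<\tau$ vanish in a neighborhood of the given $g$. So its gradient has norm at most $LY$, where
\[
Y=\Big(\sum_j|u_j|^2\min(1,|r_j|^2/\tau^2)^2\Big)^{1/2}.
\]
We have $\E Y\le a^2/\tau^2$, and $Y$ is $(2\mu L/\tau)$-Lipschitz in $g$. Applying (F1) first to $Y$ and then to $\ip u{\phi_\tau(r)}$ proves (\ref{eq:noise}).

Suppose that $a>L\sqrt\mu$. Put $\tau=a^{1/4}$ and $r'=Q\phi_\tau(r)$. Then $r'$ is odd and $L$-Lipschitz, and $\dist_\infty(r,V)\le\tau+\dist_\infty(r',V)$. Its blocks are
\[
r_j'=(I_d-P_{jj})\phi_\tau(r)_j-\sum_{i\ne j}P_{ji}\phi_\tau(r)_i .
\]
Each of the $d$ components of the last sum is covered by (\ref{eq:noise}) with $p=4$. Hence
\[
\|r_j'\|_{L^4}\le(1-\alpha/2)a+CLa^{3/2}+C\mu L^2a^{-1/4}\le(1-\alpha/4)a .
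\]
The last step uses $\mu L^2<a^2$ and $La^{1/2}\le\sqrt{c_1}$, with $c_1$ small. Replace $(r,a)$ by $(r',(1-\alpha/4)a)$ and repeat until $a\le L\sqrt\mu$. The thresholds form a geometric series, so their sum is at most $Ca^{1/4}$ for the initial $a$.

It remains to treat $a\le L\sqrt\mu$. Put $p=\log n$ and $\tau=L(\mu p)^{1/3}$. Let $D$ be the block diagonal part of $P$. The vector $y=r-PD^{-1}\phi_\tau(r)$ differs from $r$ by an element of $V$, and
\[
y_j=(r-\phi_\tau(r))_j-\sum_{i\ne j}P_{ji}P_{ii}^{-1}\phi_\tau(r)_i .
\]
Since $\|P_{ii}^{-1}\|\le2/\alpha$ and $\mu p\le1$, (\ref{eq:noise}) gives $\|y_j\|_{L^p}\le CL(\mu p)^{1/3}$. Finally $\E\|y\|_\infty\le n^{1/p}\max_j\|y_j\|_{L^p}$, and $n^{1/p}=e$.
\end{proof}

Lemma \ref{lem:spikes} will make $\E\Gamma(\xi^{(0)})$ at most a small positive number. To make it negative we lower the density from $\beta_0$ to $\beta$. Thinning is used for this purpose in \cite{ChenB}. The version below rests on Maurer's vector contraction inequality \cite{Ma}, whose short proof we include. Let $\zeta$ be uniform on the unit sphere of $\R^d$, and let $\kappa=\E|\ip\zeta e|\in(0,1]$ for a unit vector $e$.

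\begin{lemma}\label{lem:thin}
Let $\xi$ be a $\beta$-pattern and $\xi'$ a $(\beta+2s)$-pattern. Then $(1-s)\E\Gamma(\xi)+\kappa s\le\E\Gamma(\xi')$.
\end{lemma}
\begin{proof}
Take any bounded family of pairs $(a,w)\in\R\times\R^d$. For two members of it,
\[
a+a'+\kappa(|w|-|w'|)\le a+a'+\E|\ip\zeta{w-w'}|\le\E\big[\sup(a+\ip\zeta w)+\sup(a-\ip\zeta w)\big].
\]
So a uniform sign $\varepsilon$ satisfies
\begin{equation}\label{eq:contr}
\E\sup(a+\kappa\varepsilon|w|)\le\E\sup(a+\ip\zeta w).
\end{equation}

We construct $\xi'$ from $\xi$. Put $j$ into a set $U$ with probability $s$ if $\xi_j\ne0$, and with probability $2s/(1-\beta)$ if $\xi_j=0$, independently over $j$. On $U$, replace $\xi_j$ by a fresh uniform unit vector. The result is a $(\beta+2s)$-pattern.

For $j\in U$ let $\varepsilon_j=1$ if $\xi_j\ne0$. Otherwise let $\varepsilon_j$ be an independent sign with mean $-\beta/2$. Given $U$ and the blocks of $\xi$ outside $U$, these signs are independent. They are uniform, because $\beta s-2s\cdot\beta/2=0$. Write $F_{\xi_j}(w_j)$ for the $j$th term of $F_\xi(w)$. Applying (\ref{eq:contr}) once for each $j\in U$ gives
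\[
\E\Gamma(\xi')\ge\E\max_{w\in W}\Big(\sum_{j\notin U}F_{\xi_j}(w_j)+\kappa\sum_{j\in U}\varepsilon_j|w_j|\Big).
\]
By Jensen's inequality we may move the conditional expectation given $\xi$ inside the maximum. A block with $\xi_j\ne0$ then contributes $(1-s)\ip{\xi_j}{w_j}+\kappa s|w_j|$. A block with $\xi_j=0$ contributes
\[
-\Big(1-\frac{(2-\kappa\beta)s}{1-\beta}\Big)|w_j|\ge-(1-s)|w_j|+\kappa s|w_j| .
\]
The total is at least $(1-s)F_\xi(w)+\kappa s$.
\end{proof}

We now put the pieces together. The vector $v^t$ is within $\delta$ of $K_{\xi^{(0)}}$ in $\|\cdot\|_\infty$. So for $w\in W$,
\[
F_{\xi^{(0)}}(w)\le\delta+\ip{v^t}w=\delta+\ip{r^t}w\le\delta+\dist_\infty(r^t,V).
\]
Let $a$ be the right side of (\ref{eq:small}). First fix $t$ so large that $aL_t^2\le c_1$ and $\delta+Ca^{1/4}\le\kappa s/4$. This is possible because $L_t$ is linear in $t$.

Next choose $c$ so small that $\nu\le c$ and $\mu\log n\le c$ imply (\ref{eq:small}), the hypotheses of Lemma \ref{lem:spikes}, and $CL_tc^{1/3}\le\kappa s/4$. Lemma \ref{lem:spikes} gives $\E\Gamma(\xi^{(0)})\le\kappa s/2$. Lemma \ref{lem:thin} then gives $\E\Gamma(\xi)\le-\kappa s/2$ for a $\beta$-pattern $\xi$.

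Every $w\in W$ satisfies $P_{jj}w_j=-\sum_{i\ne j}P_{ji}w_i$. Hence $\|w\|_2^2\le\|w\|_\infty\le2\mu/\alpha$. Changing $\xi_j$ lowers $\Gamma$ by at most $2|w_j|$, where $w$ is a maximizer for $\xi$. So (F3) applies with $\sigma^2=8\mu/\alpha$, and
\begin{equation}\label{eq:lower}
\Prob\big(\Gamma(\xi)>-\kappa s/4\big)\le\exp\big(-\alpha\kappa^2s^2/(256\mu)\big).
\end{equation}
The two bounds combine into our main result.

\begin{theorem}[Exact weak threshold -- incoherent $A$]\label{thm:main}
Fix $d\ge1$ and $\alpha,\beta\in(0,1)$. There is $c=c(\alpha,\beta,d)>0$ such that the following holds for every $n\ge2$ and every matrix $A$ with $dn$ columns and $\nu\le c$. Let the support of $x$ be a uniformly random set of $k$ blocks. Let the directions of its nonzero blocks be independent and uniform, and let their magnitudes be arbitrary.
\begin{enumerate}
\item Suppose $\alpha>\alpha_w(\beta)$, $k\le\beta n$ and $\mu\le c/\log n$. Then with probability at least $1-2e^{-c/\mu}$,
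\[
\|x+w\|_1\ge\|x\|_1+c\|w\|_1\qquad\text{for all }w\in\ker A .
\]
In particular, $x$ is the unique solution of (\ref{eq:l1}).
\item Suppose $\alpha<\alpha_w(\beta)$, $k\ge\beta n$ and $\mu\le c$. Then with probability at least $1-2e^{-cn}$, $x$ is not a solution of (\ref{eq:l1}).
\end{enumerate}
\end{theorem}
\begin{proof}
For $\beta$-patterns, and without the factors $2$, the claims follow from (\ref{eq:lower}), (\ref{eq:upper}) and Theorem \ref{thm:null}. Adding a block to the support increases $F_\xi$ and shrinks $K_\xi$. So, conditionally on $|S|$, the probability in (\ref{eq:lower}) is nondecreasing in $|S|$ and the probability in (\ref{eq:upper}) is nonincreasing. The binomial variable $|S|$ has a median between $\lfloor\beta n\rfloor$ and $\lceil\beta n\rceil$. Passing to support size $k$ therefore costs at most a factor of two.
\end{proof}

For $d=1$, (\ref{eq:tau}) turns (\ref{eq:aw}) into $\alpha_w=\beta+(1-\beta)\Prob(|Z|>\tau)$ and $\alpha_w\tau=(1-\beta)\sqrt{2/\pi}\,e^{-\tau^2/2}$. Eliminating $\tau$ gives the characterization found in \cite{St09,St13}:
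\[
\boxed{\ (1-\beta)\sqrt{\frac2\pi}\ \frac{e^{-\left(\erfinv\frac{1-\alpha_w}{1-\beta}\right)^2}}{\alpha_w}=\sqrt2\,\erfinv\frac{1-\alpha_w}{1-\beta}\ }
\]
By Theorem \ref{thm:main}, it describes every sequence of real matrices with $\nu\to0$ and $\mu\log n\to0$.

Here are some matrices, real or complex, to which the theorem applies and which need not satisfy (\ref{eq:l4}).
\begin{itemize}
\item Unit-norm tight frames with $m/n\to\alpha$ and coherence $o(1/\log n)$.
\item Dictionaries $[\,I\ \ H\,]$ with $H$ unitary and $\max|H_{ij}|=o(1/\log n)$. For instance, $H$ may be block diagonal with Hadamard blocks of any order much larger than $\log^2n$. Each row and column then needs only polylogarithmically many nonzero entries.
\item Rows kept independently with probability $\alpha$ from a unitary $H$ with $\max|H_{ij}|=o(\log^{-3/2}n)$. Hoeffding's inequality gives $\mu+\nu=O(\max|H_{ij}|\sqrt{\log n})$ with probability tending to one.
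\end{itemize}

\section{Bounding $\beta_w$ -- coherent $A$}\label{sec:coherent}

We first show that part 1 of Theorem \ref{thm:main} is optimal up to the constant. The obstruction is block diagonal, like the examples with small dependent groups of columns in \cite{CP}.

\begin{theorem}[The logarithmic scale is necessary]\label{thm:sharp}
Fix $d\ge1$ and $\alpha,\beta\in(0,1)$. For all large $N$ and all $n\ge N^3$ there is a matrix with $\mu,\nu\le1/N$ for which a vector with a $\beta$-pattern solves (\ref{eq:l1}) with probability at most
\[
\big(1-(\beta/2)^N\big)^{\lfloor n/N^3\rfloor}.
\]
In particular, the failure probability is at least $(\beta/2)^{1/\mu}$. For $N=\lfloor\log n/(2\log(2/\beta))\rfloor$ we have $\mu,\nu=O(1/\log n)$, and the failure probability tends to one.
\end{theorem}
\begin{proof}
Split the $n$ blocks into $\lfloor n/N^3\rfloor$ groups, each of a size $B$ with $N^3\le B<2N^3$. Within a group, let $H$ be the space of vectors $(u,\dots,u,0,\dots,0)$ with $N$ equal blocks, and let $\Pi$ be the projection onto $H$.

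By (F5), $H^\perp$ has a subspace of dimension $\lfloor\alpha dB\rfloor$ whose projection differs from $\alpha(I-\Pi)$ by $O(\sqrt{\log B/B})=o(1/N)$ in every entry. Let $V$ be the direct sum of these subspaces over the groups. Then $\mu,\nu\le\alpha/N+o(1/N)\le1/N$.

Fix a unit vector $u\in\R^d$. With probability $(\beta/2)^N$, the first $N$ blocks of a given group all satisfy $\ip{\xi_j}u>0$. In that case $F_\xi$ is positive on the corresponding vector of $H\subset V^\perp$, and $x$ is not a solution. These events are independent over the groups. For the last choice of $N$ we have $(\beta/2)^N\ge n^{-1/2}$, which gives the final claim.
\end{proof}

One might hope that part 2 of Theorem \ref{thm:main} needs no hypothesis beyond $m\le\alpha n$, so that no matrix does better than a Gaussian one. This is false. Our construction uses groups of nearly parallel columns. Clusters of nearby vertices were used by Barvinok, Lee and Novik \cite{BLN} to build centrally symmetric polytopes with many faces.

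\begin{theorem}[Coherent matrices can beat the Gaussian threshold]\label{thm:beat}
Let $d=1$. There is an absolute constant $C$ such that for every sufficiently small $\beta$ there are $m\times n$ matrices with
\[
m\le C\beta\sqrt{\log(1/\beta)}\;n
\]
for which (\ref{eq:l1}) recovers a vector with a $\beta$-pattern with probability tending to one as $n\to\infty$. On the other hand, $\alpha_w(\beta)\ge\beta\log(1/\beta)$ for small $\beta$.
\end{theorem}
\begin{proof}
Put $\ell=\log(1/\beta)$. The expression in (\ref{eq:aw}) is at least $\beta\ell$ if $\tau^2\ge\ell$. Otherwise it is at least $\frac12\Prob(|Z|\ge\sqrt\ell+1)$, which exceeds $\beta\ell$ for large $\ell$. This proves the last claim.

Put $\eta=e^{-\sqrt\ell}$, $N=\lfloor\eta^3/\beta\rfloor$ and $D=\lceil3\sqrt\ell\,\rceil$. There are unit vectors $u_1,\dots,u_N\in\R^D$ with $|\ip{u_i}{u_j}|\le1-\eta$ for $i\ne j$. Indeed, for a maximal such family the caps of radius $\sqrt{2\eta}$ around the $\pm u_i$ cover the sphere. So the family has at least $\frac12(2\eta)^{-(D-1)/2}\ge e^\ell\ge N$ members.

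Split the coordinates into $\lceil n/N\rceil$ groups of size at most $N$, and write $(q,i)$ for the $i$th coordinate of group $q$. Define $U:\R^n\to(\R^D)^{\lceil n/N\rceil}$ by $(Ux)_q=\sum_ix_{q,i}u_i$. We take
\[
V=U^TV_1+V_2,
\]
where $V_1\subset(\R^D)^{\lceil n/N\rceil}$ and $V_2\subset\R^n$ are independent and uniformly distributed. Their dimensions are $\lceil C'\beta n\sqrt\ell\,\rceil$ and $\lceil C'\beta n\rceil$, for a large absolute constant $C'$.

Let $S_1$ be the set of support elements that are alone in their groups, and let $S_2=S\setminus S_1$. By the law of large numbers we may assume $|S|\le2\beta n$ and $|S_2|\le2\eta^3\beta n$. We use (\ref{eq:width}) with $R=0$ and Theorem \ref{thm:gordon} twice. By (F1), a standard Gaussian $Z$ in dimension $D'$ satisfies
\begin{equation}\label{eq:tail}
\E(|Z|-\sqrt{D'}-u)_+^2\le2e^{-u^2/2}\qquad(u\ge0).
\end{equation}

Let $K_1$ be the set of $y$ with $y_q=\xi_{q,i}u_i$ for $(q,i)\in S_1$, and with $|y_q|\le1/2$ for all other groups. Take $\tau=2\sqrt D+2\sqrt{2\log(1/(\beta N))}$, so that $\tau^2=O(\sqrt\ell)$. By (\ref{eq:tail}),
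\[
\E\dist(g,\tau K_1)^2\le|S|(D+\tau^2)+2\beta N\lceil n/N\rceil=O(\beta n\sqrt\ell).
\]
So with probability tending to one there is $y\in V_1\cap K_1$. The vector $v=U^Ty$ equals $\xi$ on $S_1$ and has entries of size at most $1-\eta$ elsewhere.

Let $K_2$ be the set of vectors that equal $\xi-v$ on $S$ and have entries of size at most $\eta/2$ off $S$. This set is independent of $V_2$. With $\tau=2(1+\sqrt{2\ell})/\eta$,
\[
\E\dist(g,\tau K_2)^2\le|S|+4\tau^2|S_2|+2\beta n=O(\beta n).
\]
So with probability tending to one there is $v'\in V_2\cap K_2$.

The vector $v+v'\in V$ equals $\xi$ on $S$ and has entries of size at most $1-\eta/2$ off $S$. Hence $F_\xi(w)\le-\frac\eta2\|w_{S^c}\|_1$ for all $w\in V^\perp$. Since $\dim V_2\ge|S|$, almost surely no nonzero vector of $V_2^\perp$ is supported on $S$. By Theorem \ref{thm:null}, recovery succeeds. Averaging over $V_1$ and $V_2$ gives deterministic matrices with the same property.
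\end{proof}

\section{Discussion}\label{sec:discuss}

The threshold that \cite{St09,St13} established for Gaussian matrices holds for every matrix whose row-space projection has an asymptotically constant diagonal and off-diagonal entries $o(1/\log n)$. The logarithm enters only in the last step of Lemma \ref{lem:spikes}, and Theorem \ref{thm:sharp} shows that it has to. The condition on the diagonal cannot simply be dropped either, by an example in \cite[Section III-D]{ChenB}.

Several questions remain. The constant $c$ in Theorem \ref{thm:main} is not explicit, and our proof lets it depend on the distance from the threshold. We have not treated the nonnegative problem of \cite[Section 4]{St13}, where there are no random signs. Finally, Theorem \ref{thm:beat} shows that the best weak threshold of (\ref{eq:l1}) over all matrices is not the Gaussian one for small $\beta$. We do not know its order.

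\end{document}
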